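\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\re}{Re}

\newcommand{\Mbar}{\overline M}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\eul}{\mathsf e}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{fact}{Fact}
\newtheorem*{corollary}{Corollary}

\title{Gromov--Witten theory of surfaces with a holomorphic two-form
  and the tautological ring}
\author{Claude}
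\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
  We prove that the Gromov--Witten classes of every nonsingular
  projective surface with $p_g > 0$ lie in the tautological cohomology
  ring of the moduli space of curves.
  The genus, the curve class and the descendent insertions, odd ones
  included, are arbitrary, and nothing is assumed about the canonical
  divisors.
  We deduce that the Gromov--Witten classes of all nonsingular
  projective surfaces are algebraic.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

For a nonsingular complex projective variety $X$, classes
$\gamma_i \in H^*(X)$ and integers $k_i \ge 0$, put
\begin{multline*}
  [\tau_{k_1}(\gamma_1) \cdots \tau_{k_n}(\gamma_n)]^X_{g, \beta} := \\
  \pi_*\Big(\prod_{i = 1}^n \psi_i^{k_i} \ev_i^*(\gamma_i) \cap
  [\Mbar_{g, n}(X, \beta)]^\vir\Big) \in H_*(\Mbar_{g, n}),
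\end{multline*}
where $\pi$ forgets the map.
As in \cite{Ja17}, we call these the \emph{GW-classes} of $X$.
The tautological rings $RH^*(\Mbar_{g, n})$ form the smallest system
of subalgebras of the rings $H^*(\Mbar_{g, n})$ closed under
push-forward along the forgetful and gluing maps.
We identify homology and cohomology of $\Mbar_{g, n}$ by duality.

\begin{question}[\cite{FaPa05, LePa09, ABPZ}]
  \label{q:main}
  Are all GW-classes of $X$ tautological?
\end{question}

The answer is positive for toric varieties and homogeneous spaces by
virtual localization \cite{GrPa99}.
Janda \cite{Ja17}, building on \cite{FaPa05, OkPa06}, settled the case
of curves.
Arg\"uz, Bousseau, Pandharipande and Zvonkine \cite{ABPZ} treated
complete intersections in projective space.
Maulik and Ranganathan \cite{MaRa25} then showed that a positive
answer passes from the strata of a normal crossings degeneration to
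its general fiber.

These arguments need either a torus action or a degeneration of the
target into simpler pieces.
Already in dimension two there are rigid varieties of general type,
which have neither.
Our main result needs only a holomorphic two-form.

\begin{theorem}
  \label{thm:main}
  Let $S$ be a nonsingular projective surface with $p_g(S) > 0$.
  Then all GW-classes of $S$, absolute or relative to a nonsingular
  curve, are tautological.
\end{theorem}

For example, the theorem applies to every compact quotient of the
two-ball by a torsion-free lattice, except for the fake projective
planes.
Among minimal surfaces of general type it leaves out only finitely
many deformation classes.
We do not answer Question~\ref{q:main} for surfaces with $p_g = 0$.
However, the vanishing of unbalanced classes proved for curves in
\cite{Ja17} extends to dimension two without exception.

\begin{corollary}
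  The GW-classes of any nonsingular projective surface are linear
  combinations of algebraic classes.
  In particular, those of Hodge type $(i, j)$ with $i \neq j$ vanish.
\end{corollary}

\smallskip

The proof starts from the discovery of Lee and Parker \cite{LePa07},
made algebraic by Kiem and Li \cite{KiLi07, KiLi13}, that a two-form
localizes the virtual class to the maps into its zero divisor $D$.
In Section~\ref{sec:local} we recall this and prove the form of
deformation invariance that we need.

The divisor $D$ may be singular and nonreduced, and $S$ may have no
deformations.
In Section~\ref{sec:red} we deform only an analytic neighborhood of
$D$, together with the two-form, until the support of $D$ is smooth.
A reduction of this kind was predicted in \cite{MaPa08, KiLi07}.
The idea of deforming the germ is due to Kiem and Li, who announced the
case of reduced $D$ in \cite{KiLi07}.
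We split multiple components by an index count, using a regluing along
discs similar to that of Pardon \cite{Pa23}.

What remains are multiple elliptic fibers and total spaces of theta
characteristics.
Curves of genus zero and one are treated in Section~\ref{sec:low}.
In higher genus the localized class is the virtual class of the curve
capped with the Euler class of a real vector bundle, as found by Lee
and Parker \cite{LePa12}.
This Euler class depends on the parity of the theta characteristic and
is not given by Grothendieck--Riemann--Roch, so the result of
\cite{Ja17} does not apply directly.

In Section~\ref{sec:deg} we prove a degeneration formula for these
classes, in which only odd contact orders occur.
For spin Hurwitz numbers this phenomenon is due to Lee and Parker
\cite{LePa13}, and a numerical version for Gromov--Witten invariants
is stated as a conjecture in \cite{GKLS}.
In Section~\ref{sec:high} we eliminate the relative classes from the
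formula.
The outcome is an identity~\eqref{eq:glue} among absolute classes,
which allows an induction on the genus of the target, with the odd
insertions carried along.
The triangularity used there is modeled on \cite{MaPa06}.

\subsection*{Notations and Conventions}

Homology is Borel--Moore homology with rational coefficients, extended
to $\CC$ when we speak of Hodge types.
The point class of a curve is denoted by $\omega$, and dualizing
sheaves by $K$.
We write $M$ for a monomial in insertions $\tau_k(\gamma)$, and $p$
and $f$ for a universal curve and a universal map.

For a projective target, the comparison of cotangent lines and the
splitting axiom show that all GW-classes are tautological once those
with all $k_i = 0$ are.
We use the following results.

\begin{fact}[\cite{Ja17}, \cite{Be99}]
  \label{fact:curves}
  The GW-classes of a nonsingular projective curve, and of a product
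  of such curves, are tautological.
\end{fact}

\begin{fact}[\cite{MaRa25}]
  \label{fact:mr}
  Consider a flat morphism from a nonsingular projective variety to a
  nonsingular projective curve whose singular fibers are simple normal
  crossings divisors.
  If the strata of one singular fiber have tautological GW-classes,
  then so do the nonsingular fibers.
  Moreover, the relative GW-classes of a pair are tautological if the
  absolute GW-classes of its strata are.
\end{fact}

By these facts it suffices to prove Theorem~\ref{thm:main} for
absolute classes.

\section{Local classes}
\label{sec:local}

A \emph{pair} $(U, \theta)$ will mean a complex surface $U$, not
necessarily compact or algebraic, with a holomorphic two-form whose
zero divisor $D$ is compact.
Let $\mathcal M$ be the analytic Deligne--Mumford stack of nonconstant
stable maps to $U$ of genus $g$ with $n$ markings, and let
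$\mathfrak M$ be the stack of prestable curves.
The construction of \cite{BeFa97} applies in the analytic category
(see \cite{Pa23}).
It embeds the intrinsic normal cone $\mathfrak C$ of
$\mathcal M \to \mathfrak M$ in the vector bundle stack
$\mathfrak E = h^1/h^0(Rp_* f^* T_U)$.

The maps
\begin{equation*}
  H^1(C, f^* T_U) \to H^1(C, K_C) \cong \CC, \qquad
  \xi \mapsto \theta(\xi, df),
\end{equation*}
define a function $\sigma$ on $\mathfrak E$ which is linear on the
fibers.
By Serre duality, $\sigma$ vanishes on the fiber over $f$ exactly when
$\theta(\,\cdot\,, df) = 0$, that is, when $f$ belongs to the locus
$Z$ of maps with image in $D$.

Put $\mathfrak E^- = \{\re \sigma \le 0\}$.
Over $\mathcal M \setminus Z$ this is a bundle of closed half-spaces,
whose Borel--Moore homology is zero.
Therefore
\begin{equation}
  \label{eq:half}
  H_*(\mathfrak E^-) \cong H_*(\mathfrak E|_Z) \cong
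  H_{* - 2 \operatorname{rk} \mathfrak E}(Z).
\end{equation}
The cone $\mathfrak C$ lies in $\{\sigma = 0\}$, by \cite{KiLi13} or
by \eqref{eq:period} below.
We let $[\mathcal M]^\loc \in H_*(Z)$ be the image of $[\mathfrak C]$
under \eqref{eq:half}.
It depends only on the germ of $(U, \theta)$ along $D$, and it pushes
forward to $[\mathcal M]^\vir$.
For algebraic pairs it is the class of Kiem and Li.
Indeed, their class is the intersection of the cone with a smooth
section on which $\sigma > 0$ outside a small neighborhood of $Z$
(\cite[Section~2]{KiLi07}, \cite[Appendix]{KiLi13}), and such a
section avoids $\mathfrak E^-$ there.

The part of $Z$ of class $\beta \in H_2(D, \ZZ)$ is compact.
Using $[\mathcal M]^\loc$ and insertions from $H^*(D)$, we obtain
\emph{local classes} $[M]^U_{g, \beta} \in H_*(\Mbar_{g, n})$.
We call the pair \emph{tautological} if all its local classes are.
This can be checked on each connected component of $D$.

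\smallskip

A \emph{deformation} of a pair is a holomorphic submersion
$\mathcal U \to T$ to a disc, with a relative two-form whose zero
divisor is proper over $T$.
After shrinking, we may assume that this divisor is projective over
$T$, that $U_0$ deformation retracts onto $D_0$, and that $\mathcal U$
is diffeomorphic to $U_0 \times T$.
This gives maps $H_2(D_s) \to H_2(D_0)$ and $H^*(D_0) \to H^*(D_s)$.
For $\beta \in H_2(D_0, \ZZ)$, the period
\begin{equation*}
  w(t) = \int_\beta \theta_t
\end{equation*}
is holomorphic and $w(0) = 0$.
In our deformations $w$ need not vanish identically, and then the
lifting hypothesis in the deformation invariance theorem of
\cite{KiLi13} can fail.
We use the following substitute.

\begin{proposition}
  \label{prop:def}
  Suppose that $s \in T$ is joined to $0$ by a real analytic arc
  $\Gamma$ on which $\re w \le 0$.
  Then for all insertions from $H^*(D_0)$,
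  \begin{equation*}
    [M]^{U_0}_{g, \beta} = \sum_{\beta' \mapsto \beta} [M]^{U_s}_{g, \beta'}.
  \end{equation*}
\end{proposition}
\begin{proof}
  Let $\mathcal M$, $Z$, $\mathfrak C$ and $\mathfrak E$ now refer to
  maps of class $\beta$ to the fibers of $\mathcal U$, relative to
  $\mathfrak M \times T$.
  Let $\epsilon\colon \mathfrak D \to \CC$ be the deformation to the
  normal cone \cite{KKP}.
  Its fiber over $0$ is $\mathfrak C$, and its other fibers are
  $\mathfrak M \times T$.
  We claim that along a holomorphic arc in $\mathfrak D$ which passes
  through $\xi \in \mathfrak C$ and is not contained in $\mathfrak C$,
  \begin{equation}
    \label{eq:period}
    \lim w(t)/\epsilon = \sigma(\xi),
  \end{equation}
  for a suitable fixed normalization of $H^1(C, K_C) \cong \CC$.

  Parametrize the arc so that $\epsilon = u^k$.
  It gives a family of curves $C_u$, a function $t(u)$, and a stable
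  map $C_u \to U_{t(u)}$ defined modulo $u^k$.
  The point $\xi$ is the obstruction to extending this map modulo
  $u^{k + 1}$.
  Cover $C_0$ by small discs, one in the smooth locus of each
  component, and by the complement of smaller concentric discs.
  Both pieces are Stein, so the graphs of $f$ over them have Stein
  neighborhoods \cite{Si76}.
  After shrinking the pieces slightly, the given jets therefore extend
  to holomorphic families of maps $f'_u$ and $f''_u$ to $U_{t(u)}$.
  On the overlaps we have
  $f'_u - f''_u = u^k \tilde\xi + O(u^{k + 1})$, where $\tilde\xi$ is a
  \v Cech representative of $\xi$.
  The class $\beta$ is represented by the two holomorphic pieces,
  joined by thin cylinders along one circle in each disc.
  The form $\theta_{t(u)}$ restricts to zero on the holomorphic
  pieces.
  Hence
  \begin{equation*}
    w(t(u)) = u^k \oint \theta(\tilde\xi, df) + O(u^{k + 1}),
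  \end{equation*}
  which is \eqref{eq:period}.

  Let $\mathfrak C^-$ be the intersection of $\mathfrak C$ with the
  closure of $\mathfrak M \times \Gamma \times \RR_{> 0}$ in
  $\mathfrak D$.
  The curve selection lemma in a smooth chart, together with
  \eqref{eq:period}, gives
  $\mathfrak C^- \subset \mathfrak E^-|_\Gamma$.
  Consider the boundary map
  \begin{equation*}
    H_{* + 1}(\mathfrak M \times \Gamma \times \RR_{> 0}) \to
    H_*(\mathfrak C^-).
  \end{equation*}
  For $t \in \Gamma$, the deformation space of
  $\mathcal M_t \to \mathfrak M$ is closed in $\mathfrak D$.
  So the boundary of $[\mathfrak M \times \{t\} \times \RR_{> 0}]$ is
  the class of the intrinsic normal cone of $\mathcal M_t$.
  The former class is independent of $t \in \Gamma$.
  By \eqref{eq:half}, the classes $[\mathcal M_0]^\loc$ and
  $[\mathcal M_s]^\loc$ agree in the homology of the compact stack
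  $Z|_\Gamma$.
  It remains to cap with the insertions and push forward.
\end{proof}

We will use the proposition in two ways.
\begin{enumerate}
\item[(D1)] If $(U_s, \theta_s)$ is tautological for all small
  $s \neq 0$, then so is $(U_0, \theta_0)$.
  Indeed, for each $\beta$ there is a nonconstant arc $\Gamma$ as
  above, because $w(0) = 0$.
\item[(D2)] If the curves $(D_t)_\red$ form a smooth family, then
  $w = 0$ and the local classes are constant.
\end{enumerate}

\section{Reduction to smooth curves}
\label{sec:red}

Let $X$ be a nonsingular connected projective curve and $N$ a line
bundle with $N^{m + 1} \cong K_X$, where $m \ge 1$.
The total space of $N$ carries a two-form with zero divisor $mX$,
locally equal to $y^m\, dx \wedge dy$.
We call it a \emph{model pair}, and for $m = 1$ a \emph{spin curve}.

A pair with $D = mX$ has the same local classes as the model pair of
its normal bundle.
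To see this, blow up $X \times 0$ in $U \times \CC$, remove the proper
transform of $U \times 0$, and apply (D2) to the extension of
$t^{-m - 1}\theta$.
The aim of this section is to reduce Theorem~\ref{thm:main} to the
following statement.

\begin{theorem}
  \label{thm:red}
  The following model pairs are tautological:
  \begin{enumerate}
  \item[(a)] those where $X$ has genus one and $N$ has order $m + 1$;
  \item[(b)] all spin curves.
  \end{enumerate}
\end{theorem}

\subsection{Regluing}

Let $(U, \theta)$ be a pair with $D = \sum m_i D_i$.
Around one general point of each $D_i$, choose disjoint charts
$Q_i = \{|x| < 3,\ |y| < 2\rho\}$ in which
$\theta = y^{m_i}\, dx \wedge dy$.
Below, a set such as $\{|x| \le 1\}$ means the union over all $i$ of
the corresponding subsets of $Q_i \cap \{|y| < \rho\}$.

The curve $D \setminus \{|x| \le 1/2\}$ has no compact component, so
it is Stein.
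By \cite{Si76} it has a Stein neighborhood $W'$ which meets $D$ in no
other points and avoids the compact sets given by $|x| \le 2$,
$|y| = \rho$.
Choose an open set $W \Subset W'$ containing
$D \setminus \{|x| < 1\}$, and $0 < \delta < \rho/2$ such that $W$
contains $\{1 \le |x| \le 2,\ |y| \le 2\delta\}$.
Put $W^+ = W \setminus \{|x| \le 1\}$.

We need three function spaces.
\begin{itemize}
\item $\mathcal A$ is the Hilbert space of series
  $\sum_{k \in \ZZ} c_k x^k$ with
  $\sum (1 + k^2)(1 + 4^k)|c_k|^2 < \infty$.
  These are the holomorphic functions on $1 < |x| < 2$ with boundary
  values of Sobolev class $H^1$, so multiplication is continuous.
  Write $\mathcal A = \mathcal A_+ \oplus \mathcal A_-$ for the
  splitting into terms with $k \ge 0$ and $k < 0$.
\item $\mathcal B$ is the Banach algebra of series
  $\sum_{j \ge 0} b_j y^j$ with $b_j \in \mathcal A$ and
  $\sum \|b_j\| \delta^j < \infty$.
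\item $\mathcal H$ is the Hilbert space of square integrable
  holomorphic two-forms $\eta$ on $W^+$ whose expansions
  $\sum_j \eta_{ij}(x) y^j\, dx \wedge dy$ in the charts $Q_i$ satisfy
  $\eta_{ij} \in \mathcal A$ and
  $\sum \|\eta_{ij}\|^2 (2\delta)^{2j} < \infty$.
\end{itemize}

For $a \in \mathcal A^m$ let
$F_a(z) = z^{m + 1}/(m + 1) + \sum_{j < m} a_j z^j$.
The map
\begin{equation*}
  \mathcal A^m \times \mathcal B \to \mathcal B, \qquad
  (a, v) \mapsto F_a(y + v),
\end{equation*}
has the invertible derivative $(a, v) \mapsto \sum a_j y^j + y^m v$ at
the origin.
Apply the inverse function theorem to the primitive, in $y$, of the
coefficient of $\theta + \eta$.
For small $\eta \in \mathcal H$ we obtain a coordinate $z = y + v$
over the annulus $1 < |x| < 2$ in $Q_i$ such that
\begin{equation}
  \label{eq:normal}
  \theta + \eta = \Big(z^{m_i} + \sum_{j \le m_i - 2} b_{ij}(x) z^j\Big)
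  dx \wedge dz, \qquad b_{ij} = \eta_{ij} + O(\|\eta\|^2).
\end{equation}
Both $v$ and $b_{ij} \in \mathcal A$ depend holomorphically on $\eta$.
Let $\Phi(\eta)$ be the collection of the $\mathcal A_-$-components of
the $b_{ij}$.

If $\Phi(\eta) = 0$, the right-hand side of \eqref{eq:normal} extends
to $|x| < 2$.
We can then glue $W^+$ to the bidiscs $\{|x| < 2,\ |z| < \delta/2\}$
by $(x, y) \mapsto (x, y + v)$, and the two-forms match.
After restriction to a small neighborhood of $D$, every holomorphic
arc $\eta_s$ in $\Phi^{-1}(0)$ with $\eta_0 = 0$ thus gives a
deformation of $(U, \theta)$.

\begin{lemma}
  \label{lem:smooth}
  If $D = m D_\red$, there is a deformation in which $D_s$ is $m$
  times a nonsingular curve for all small $s \neq 0$.
\end{lemma}
\begin{proof}
  Write $\theta = h_0^m \theta'$, where $h_0$ is the canonical section
  of $\OO(D_\red)$.
  Since $W'$ is Stein, there is a section $h_1$ of $\OO(D_\red)$ on
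  $W'$ which is nonzero at the singular points of $D_\red$.
  Put $\theta + \eta_s = (h_0 + s h_1)^m \theta'$.
  For each $x$, the polynomial in \eqref{eq:normal} has a single root
  and no term $z^{m - 1}$.
  It therefore equals $z^m$, and $\Phi(\eta_s) = 0$.
  The curve $h_0 + s h_1 = 0$ is nonsingular for small $s \neq 0$.
\end{proof}

\subsection{Multiple components}

\begin{lemma}
  \label{lem:split}
  Put $D' = D - D_\red$ and assume $D' \cdot D_\red > 0$.
  Then there are a deformation and an index $i$ such that, for all
  small $s \neq 0$, the divisor $D_s$ meets a general disc
  $x = \mathrm{const}$ of the $i$th chart in at least two distinct
  points.
\end{lemma}
\begin{proof}
  Let $\mathcal F = K_U|_{D'}$ and let $\Phi'$ be the derivative of
  $\Phi$ at $0$.
  By \eqref{eq:normal}, we have $\Phi'(\eta) = 0$ exactly when
  $\eta|_{D'}$ extends over the discs.
  This gives a map $\ker \Phi' \to H^0(\mathcal F)$.
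  It is surjective, because sections over $D' \cap W'$ extend to the
  Stein manifold $W'$.

  Next we show that the image of $\Phi'$ has codimension at most
  $h^1(\mathcal F)$.
  An element of the target of $\Phi'$ is a collection $\varphi$ of
  forms $\sum_{j \le m_i - 2} \varphi_{ij} y^j\, dx \wedge dy$ with
  $\varphi_{ij} \in \mathcal A_-$.
  It is a \v Cech cocycle for the cover by $\{|x| < 2\}$ and the
  complement of $\{|x| \le 1\}$.
  Suppose that its class in $H^1(\mathcal F)$ is zero.
  Then $\varphi = \eta' - \zeta'$ on $D'$, with $\zeta'$ defined on the
  first set and $\eta'$ on the second.
  On $W'$ we can likewise write $\varphi = \eta - \zeta$.
  The differences $\eta' - \eta$ and $\zeta' - \zeta$ glue to a section
  over $D' \cap W'$.
  Extending it to $W'$ and adding it to $\eta$ and $\zeta$, we may
  assume $\zeta|_{D'} = \zeta'$.
  The form $\zeta = \eta - \varphi$ is holomorphic across both
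  $|x| = 1$ and $|x| = 2$, so $\eta \in \mathcal H$.
  As $\zeta'$ is holomorphic on the whole discs,
  $\Phi'(\eta) = \varphi$.

  Choose $\Lambda \subset \ker \Phi'$ mapping isomorphically to
  $H^0(\mathcal F)$.
  On $\Lambda \oplus (\ker \Phi')^\perp$ the operator $\Phi'$ is
  Fredholm with kernel $\Lambda$.
  By the implicit function theorem, the zero set of $\Phi$ in this
  space is cut out near $0$ by at most $h^1(\mathcal F)$ equations in a
  manifold with tangent space $\Lambda$.
  Riemann--Roch gives
  \begin{equation*}
    \chi(\mathcal F) = D \cdot D' - \tfrac12 D' \cdot (D' + D)
    = \tfrac12 D' \cdot D_\red > 0.
  \end{equation*}
  So the zero set contains an arc
  $\eta_s = s^k \lambda + O(s^{k + 1})$ with
  $0 \neq \lambda \in \Lambda$.

  The section of $\mathcal F$ defined by $\lambda$ is nonzero, and $D'$
  has no embedded points.
  Hence $\lambda_{ij} \neq 0$ for some $i$ and some $j \le m_i - 2$.
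  Then $b_{ij}(\eta_s) \neq 0$ for small $s \neq 0$.
  For general $x$ the polynomial in \eqref{eq:normal} is not $z^{m_i}$
  and its roots sum to zero, so it has at least two distinct roots.
\end{proof}

Recall that $D$ is \emph{numerically connected} if $A \cdot B > 0$
whenever $D = A + B$ with $A$ and $B$ effective and nonzero.

\begin{lemma}
  \label{lem:connected}
  If all spin curves are tautological, then so is every pair with $D$
  numerically connected.
\end{lemma}
\begin{proof}
  If $D$ is reduced, apply Lemma~\ref{lem:smooth} and (D1).
  In general, shrink $U$ and choose $h \in H^2(U, \ZZ)$ positive on
  every $D_i$.
  We induct on $h \cdot D'$.
  If $D' \neq 0$, then $D' \cdot D_\red > 0$, and we take the
  deformation of Lemma~\ref{lem:split}.

  After a finite base change, the components of $D_s$ for small
  $s \neq 0$ are the fibers of divisors in $\mathcal U$ which are
  proper and flat over $T$.
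  So every decomposition of $D_s$ into nonzero effective divisors
  specializes to such a decomposition of $D$, with the same homology
  classes.
  Hence $D_s$ is numerically connected, and $h$ is positive on its
  components.
  Moreover, $(D_s)_\red$ specializes to $\sum n_i D_i$, where all
  $n_i \ge 1$ and some $n_i \ge 2$.
  Thus $h \cdot D'_s < h \cdot D'$, and we conclude by induction and
  (D1).
\end{proof}

\subsection{Projective surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming
  Theorem~\ref{thm:red}]
  For $\beta = 0$ the GW-classes are polynomials in $\psi$- and
  $\lambda$-classes.
  For $\beta \neq 0$ they are finite sums of local classes of
  $(S, \theta)$, for any nonzero two-form $\theta$.

  Choose $\theta$ on the minimal model.
  After deforming $S$, we may assume that it is the blow-up of its
  minimal model at distinct points where $\theta \neq 0$.
  Each exceptional curve is then a connected component of the zero
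  divisor, of multiplicity one, and (b) applies to it.
  So we may assume that $S$ is minimal.
  If $S$ is a K3 or abelian surface, $D$ is empty.
  If $S$ is of general type, $D$ is nef and big, hence numerically
  connected \cite[Section~VII.6]{BHPV}, and Lemma~\ref{lem:connected}
  applies.

  It remains to consider an elliptic fibration.
  By the canonical bundle formula \cite[Section~V.12]{BHPV}, each
  connected component of $D$ is supported on a fiber $rF$ of some
  multiplicity $r \ge 1$.
  Near it we have $\theta = z^k \theta'$, where $z$ is a coordinate on
  the base and $\theta'$ has divisor $(r - 1)F$.
  If $k > 0$, deform $\theta$ to $(z^k - s)\theta'$.
  The zero divisor becomes the disjoint union of $(r - 1)F$ and $k$
  nonsingular reduced fibers, and (b) applies to the latter.
  If $r \ge 2$, then $F$ is reduced and $\OO_F(F)$ has order $r$.
  By Lemma~\ref{lem:smooth} we can deform $F$ to a nonsingular curve of
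  genus one.
  The $r$th power of its normal bundle is trivial by adjunction, and
  the lower powers have no sections by semicontinuity.
  So (a) applies.
\end{proof}

\section{Genus zero and one}
\label{sec:low}

For the spin curve $(\PP^1, \OO(-1))$ we have $Z = \mathcal M$, and
the localized class is the virtual class of $\PP^1$ capped with the
top Chern class of $R^1 p_* f^* \OO(-1)$.
This pair is tautological by virtual localization \cite{GrPa99}.
The next lemma proves part (a) of Theorem~\ref{thm:red}, and part (b)
in genus one.

\begin{lemma}
  \label{lem:one}
  Let $E$ have genus one and let $N$ have order $r \ge 1$.
  The model pair with $m = \max(r - 1, 1)$ is tautological.
\end{lemma}
\begin{proof}
  These model pairs form a connected family whose monodromy on
  $H^1(E)$ has finite index in $\mathrm{SL}_2(\ZZ)$.
  By (D2) the local classes, as multilinear functions of the
  insertions, are invariant under the monodromy, and hence under
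  $\mathrm{SL}_2$.
  In particular, they do not depend on the choice of $N$ of order $r$.

  For $r \ge 2$, let $C \to B$ be a cyclic cover of degree $r$ of an
  elliptic curve, totally ramified over two points and \'etale
  elsewhere.
  For $r = 1$, let $C = B$ have genus two.
  Let $\ZZ/r$ act faithfully by translations on an elliptic curve
  $\tilde E$, with quotient $E$, and put
  $S = (C \times \tilde E)/(\ZZ/r)$.
  The product of general one-forms on $B$ and $E$ is a two-form on $S$
  with divisor $m(F_1 + F_2)$.
  Each $F_i$ maps isomorphically to $E$ and has a normal bundle of
  order $r$.
  Take insertions pulled back from $E$, and sum the GW-classes of $S$
  over $\beta \in \{d[F_1], d[F_2]\}$.
  The result is twice the local class of degree $d$.
  So it suffices to show that $S$ has tautological GW-classes.

  Let $\tilde E$ vary in the elliptic modular surface $\mathcal E$ of
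  level $3r$, whose singular fibers are cycles of $3r$ rational curves.
  Choose a cusp, and a section of order $r$ whose translations permute
  the components over that cusp freely.
  Then $(C \times \mathcal E)/(\ZZ/r)$ is nonsingular near the fiber
  over the cusp.
  This fiber is a cycle of three copies of $C \times \PP^1$, meeting
  along copies of $C$.
  We make the other fibers semistable after a base change which is
  \'etale over the chosen cusp.
  Facts~\ref{fact:curves} and~\ref{fact:mr} now apply.
\end{proof}

\section{Degeneration of spin curves}
\label{sec:deg}

\subsection{The Euler class}

We use a finite-dimensional version of the obstruction bundle of
\cite{LePa12}, in the spirit of the construction of Witten's class in
\cite{PoVa01}.

Consider a family $p$ of twisted nodal curves, a line bundle $L$ on
it, and a homomorphism $\phi\colon L^2 \to K_p$.
We allow $\phi$ to have logarithmic poles at markings whose isotropy
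group acts nontrivially on $L$, since sections of $L$ vanish there.
On each fiber we obtain a pairing
\begin{equation}
  \label{eq:pairing}
  H^0(C, L) \otimes H^1(C, L) \to H^1(C, K_C) = \CC.
\end{equation}
Assume that no nonzero section pairs trivially with $H^1(C, L)$.
Represent $Rp_* L$ by a complex of vector bundles
$\partial\colon A \to B$.
(Our complexes will be pulled back from spaces of ordinary twisted
stable maps, where such resolutions exist.)

Call a continuous bilinear form $q\colon A \otimes B \to \CC$
\emph{adapted} if $q(a, \partial a) = 0$ for all $a$, and $q$ induces
\eqref{eq:pairing} on $\ker\partial \otimes B$ at every point.
Locally on the base, choose a union $H$ of disjoint sections in the
smooth untwisted locus such that $R^1 p_* L(H) = 0$.
Take $A = p_* L(H)$ and $B = p_*(L(H)|_H)$, and lift $b \in B$
linearly to a germ $\hat b$ of a meromorphic section along $H$.
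The form
\begin{equation}
  \label{eq:q}
  q(a, b) = \Res_H \phi\big((a - \tfrac12 \widehat{\partial a})\, \hat b\big)
\end{equation}
is adapted, because $2q(a, \partial a) = \Res_H \phi(a^2) = 0$ by the
residue theorem.
Adapted forms pull back under quasi-isomorphisms and form a convex
set, so they exist globally.

Choose a Hermitian metric on $B$, and define an antilinear map
$q^\dagger\colon A \to B$ by $(b, q^\dagger a) = q(a, b)$.
Since $\partial a$ and $q^\dagger a$ are orthogonal, our assumption
implies that $\partial + q^\dagger$ is injective on every fiber.
Its cokernel is a real vector bundle of rank $-2\chi(L)$, oriented by
the complex orientations of $A$ and $B$.
Let $\eul(L)$ be its Euler class.

By convexity, $\eul(L)$ is independent of $q$ and of the metric.
It is also independent of the resolution, because homotopy equivalent
two-term complexes of topological bundles become isomorphic after
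adding acyclic summands.
So $\eul(L)$ depends only on $Rp_* L$ and the pairings
\eqref{eq:pairing}.
It commutes with base change and is multiplicative for orthogonal
direct sums.

For a spin curve $(X, N)$ we take $L = f^* N$, with $\phi$ given by
$df\colon f^* K_X \to K_p$.
By Serre duality, a section pairing trivially with $H^1(C, L)$
vanishes on all components not contracted by $f$.
Since $L$ is trivial on each connected contracted subcurve, the
section is zero.
So $\eul(f^* N)$ is defined in every degree $d > 0$.

\begin{lemma}
  \label{lem:euler}
  For a spin curve,
  $[\mathcal M]^\loc = \eul(f^* N) \cap [\Mbar_{g, n}(X, d)]^\vir$.
\end{lemma}
\begin{proof}
  The projection $\mathcal M \to \Mbar_{g, n}(X, d)$ has the relative
  obstruction theory $(Rp_* f^* N)^\vee$, compatible with the two
  absolute ones.
  At a point given by $f$ and $a \in H^0(f^* N)$, the restriction of
  $\sigma$ to $H^1(f^* N)$ is, up to a constant, the pairing with $a$.
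  It vanishes only for $a = 0$.
  By \cite[Theorem~2.9]{CKL}, the class $[\mathcal M]^\loc$ is the
  cosection localized virtual pullback of
  $[\Mbar_{g, n}(X, d)]^\vir$.

  For an integral cycle $V$, this pullback is computed as follows.
  The preimage of $V$ is the zero locus of the section $\partial$ of
  $B$ on the total space of $A|_V$.
  We intersect its normal cone with a section on which the cosection
  is positive away from $V$, for example with $q^\dagger$.
  The cone is the limit of the graphs of $-\lambda\partial$ as
  $\lambda \to \infty$.
  These graphs and their limit lie in $\{q(a, b) = 0\}$, so they meet
  the graph of $q^\dagger$ only where $a = 0$.
  The result is therefore the localized Euler class of the section
  $\partial + q^\dagger$, which is $\eul(f^* N) \cap [V]$.
\end{proof}

\subsection{The degeneration formula}

Let $(X_1, N_1)$ and $(X_2, N_2)$ be spin curves with points $x_1$ and
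$x_2$.
On the square root stack of $X_i$ at $x_i$, the line bundle
$N_i(\frac12 x_i)$ is a square root of $K_{X_i}(x_i)$.
Gluing gives a twisted nodal curve with a square root of its dualizing
sheaf.
It is the special fiber of a family $(\mathcal X, N) \to T$ with
nonsingular total space.
We write $X_1 \# X_2$ for a general fiber.
The genus and the parity are additive, and spin curves of given genus
and parity form a connected family \cite{Co89}.
Every class in $H^1(X_1 \# X_2) = H^1(X_1) \oplus H^1(X_2)$ extends
over the family, and $\omega$ can be specialized to either component.

We apply the degeneration theory of Li \cite{Li02} in the form given
by Abramovich and Fantechi \cite{AbFa16}, which allows orbifold
targets.
They construct a stack, proper over $T$, of twisted stable maps
transversal to expansions of the fibers of $\mathcal X$, and similar
stacks of relative maps for the two components.
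We use the following results from \cite[Sections~4 and~5]{AbFa16}.
\begin{itemize}
\item The virtual class of the special fiber is a linear combination
  of push-forwards of virtual classes of stacks $\mathcal K$, one for
  each splitting of the discrete data.
  A point of $\mathcal K$ consists of two relative maps and a gluing.
\item The morphism $\mathcal K \to \mathcal K_1 \times \mathcal K_2$
  to the product of the relative spaces is proper and \'etale, since
  our gluing divisor has dimension zero.
  The virtual class of $\mathcal K$ is pulled back along it.
\item The relative theory with disconnected sources is the product of
  the connected theories.
\end{itemize}

The class $\eul(f^* N)$ is defined on the whole family of moduli
spaces.
Indeed, the dualizing sheaf of an expansion is pulled back from
$\mathcal X$, and the argument before Lemma~\ref{lem:euler} applies to
the map to the expansion.

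Let $\nu$ be the partition of $d$ formed by the contact orders of the
underlying maps of coarse curves.
The isotropy group at a relative marking acts nontrivially on $f^* N$
exactly when its contact order is odd.
So if all parts of $\nu$ are odd, $\eul(f^* N)$ is also defined on the
relative spaces.
Capping their virtual classes with it and with insertions, we obtain
classes $[M | \nu]^{X_i}$ on moduli spaces of curves with $\ell(\nu)$
additional markings.

From now on, sources may be disconnected, with positive degree on each
connected component.
We fix $d$, sum over all genera, and omit both from the notation.
We read $\Mbar_{0, 1}$ and $\Mbar_{0, 2}$ as points.

\begin{proposition}
  \label{prop:deg}
  Let $M_i$ be a monomial in insertions from
  $H^1(X_i) \oplus H^2(X_i)$.
  Then
  \begin{equation*}
    [M_1 M_2]^{X_1 \# X_2} = \sum_\nu \mathfrak z(\nu)\,
    \iota_*\big([M_1 | \nu]^{X_1} \times [M_2 | \nu]^{X_2}\big),
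  \end{equation*}
  where $\nu$ runs over the partitions of $d$ into odd parts and
  $\iota$ glues the relative markings.
  Here
  $\mathfrak z(\nu) = |\Aut \nu|^{-1} \prod_j \mathfrak z_{\nu_j}$,
  for positive constants $\mathfrak z_k$ independent of the curves.
\end{proposition}
\begin{proof}
  By Lemma~\ref{lem:euler} and specialization, the left-hand side is a
  sum of contributions from the stacks $\mathcal K$.
  If all contact orders are odd, sections of $L = f^* N$ vanish at the
  gluing nodes.
  Then $Rp_* L$ is the orthogonal sum of the complexes of the connected
  components of the two sides.
  These complexes do not change when trivial covers of bubbles are
  contracted or the twisting is increased.
  So $\eul(L)$ is the product of the Euler classes of the connected
  relative theories, and we obtain the stated terms with the
  coefficients of \cite{AbFa16}.

  Suppose that a gluing node $x$ has even contact order.
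  We show that $\mathcal K$ contributes zero.
  The gluing includes an isomorphism between the two maps at $x$.
  Composing it with a generator of the isotropy group of the target
  node defines an automorphism of $\mathcal K$ over
  $\mathcal K_1 \times \mathcal K_2$.
  This automorphism preserves the virtual class, the insertions and the
  map to the moduli space of curves.
  The generator acts on $N$ by $-1$.
  So the automorphism replaces $L^+ = L$ by the line bundle $L^-$
  obtained by changing the sign of the gluing at $x$.
  It suffices to prove that $\eul(L^-) = -\eul(L^+)$.

  Let $\tilde L$ be the pullback of $L$ to the normalization at $x$,
  and represent $Rp_* \tilde L$ by $\partial\colon A \to B$.
  The fiber $I = L|_x$ is a line bundle on $\mathcal K$.
  As $\phi$ is an isomorphism near $x$, the residue on the first branch
  trivializes $I^2$, so $I$ has a complex conjugation.
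  Represent the evaluations on the two branches by continuous bundle
  maps $u, v\colon A \to I$.
  Then $Rp_* L^\pm$ is represented by
  \begin{equation*}
    \partial^\pm = (\partial, u \mp v)\colon A \to B \oplus I.
  \end{equation*}
  We claim that there is one form $q$ on $A \otimes B$ such that both
  \begin{equation*}
    q^\pm(a, (b, z)) = q(a, b) + \tfrac12 (u(a) \pm v(a))\, z
  \end{equation*}
  are adapted.
  This condition is convex, so we may work locally, with the resolution
  given by a divisor $H$.
  We take $H$ so large that $(u, v)$ is surjective.
  The comparison map to this resolution can then be changed by a
  homotopy so as to commute with $u$ and $v$.
  Define $q$ by \eqref{eq:q}.
  The residue theorem now gives
  $2q(a, \partial a) = v(a)^2 - u(a)^2$, so
  $q^\pm(a, \partial^\pm a) = 0$.
  By polarization, for $a \in \ker\partial^\pm$ the functional
  $q^\pm(a, \cdot)$ descends to $H^1(L^\pm)$.
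  It agrees with \eqref{eq:pairing} on $B$, which surjects onto
  $H^1(L^\pm)$.
  This proves the claim.

  With a suitable multiple of the natural metric on $I$, we have
  \begin{equation*}
    \partial^\pm + (q^\pm)^\dagger =
    \big(\partial + q^\dagger,\ (u \mp v) + \overline{(u \pm v)}\big).
  \end{equation*}
  The two maps differ by the conjugation of $I$, which reverses the
  orientation.
  Hence their cokernels have opposite Euler classes.
\end{proof}

\section{Higher genus}
\label{sec:high}

\subsection{Correspondences}

Let $I$ and $J$ be finite sets.
Consider the products $\prod_v \Mbar_{g_v, n_v}$ which parametrize
possibly disconnected curves marked by $I \sqcup J$.
A \emph{correspondence} from $I$ to $J$ is a formal sum of homology
classes on these products, finite in each homological degree.
We discard all terms having a connected component without markings.
Correspondences are composed by gluing markings and stabilizing, and
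transposed by exchanging $I$ and $J$.
The identity is a union of two-pointed rational curves.
A correspondence is \emph{tautological} if it is a sum of products of
tautological classes.
Tautological correspondences are closed under composition and include
all those of degree zero.

We consider matrices indexed by the partitions of $d$ into odd parts.
The $(\mu, \nu)$-entry is a correspondence from the parts of $\nu$ to
the parts of $\mu$, invariant under $\Aut\mu \times \Aut\nu$.
These matrices form a ring, whose unit has the averaging operators on
the diagonal.
If the degree zero part of a matrix is invertible, a geometric series
inverts the matrix.
The inverse is then tautological if the matrix is.

Put
\begin{equation*}
  \tau_\mu = \prod_i \tau_{(\mu_i - 1)/2}(\omega), \qquad
  \mathsf C = \big([\tau_\mu | \nu]^{\PP^1}\big)_{\mu, \nu}.
\end{equation*}
We will show that $\mathsf C$ is invertible.
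We do not need to know whether it is tautological.

\subsection{Invertibility}

Consider a connected component of a source contributing to
$[\tau_\mu | \nu]^{\PP^1}$.
If it has genus $g$, degree $d'$ and $\ell$ relative markings, it has
$b = 2g - 2 + d' + \ell$ free branch points, and its Euler class has
real degree $b$.
Its class thus has homological degree
\begin{equation}
  \label{eq:dim}
  \sum_j (\nu_j - 1) + 2(g + \ell - 1) - \sum_i (\mu_i - 1),
\end{equation}
where the sums run over the markings on this component.
In a term of total degree zero, \eqref{eq:dim} must vanish for every
component.

\begin{lemma}
  \label{lem:nonzero}
  The connected genus zero invariant
  $c_k = \langle \tau_k(\omega) | (2k + 1) \rangle$ of the spin curve
  $\PP^1$ is nonzero for all $k \ge 0$.
\end{lemma}
\begin{proof}
  Let $P_{k, l} = \langle \tau_k(\omega) \tau_l(\omega) \rangle$ be the
  connected absolute invariant of genus zero and degree $k + l + 1$.
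  The mirror theorem for the concave bundle $\OO(-1)$ \cite{Gi98} gives
  $\langle \tau_k(\omega) \rangle = (-1)^k k!/((k + 1)!)^2$ in degree
  $k + 1$.
  By the divisor equation, $P_{k, 0} = (-1)^k/(k + 1)!$.
  On $\Mbar_{0, 2}(\PP^1, d)$, the class $\psi_1 + \psi_2$ is the
  boundary divisor separating the markings.
  At the node, the diagonal is multiplied by $c_1(\OO(-1))$, giving
  $-\omega \otimes \omega$.
  Hence $P_{k + 1, l} + P_{k, l + 1} = -P_{k, 0} P_{0, l}$, and by
  induction on $l$,
  \begin{equation*}
    P_{k, l} = \frac{(-1)^{k + l}}{k!\, l!\, (k + l + 1)}.
  \end{equation*}

  Now compute $P_{k, l}$ by Proposition~\ref{prop:deg} for
  $\PP^1 \# \PP^1$, with one marking on each side.
  By \eqref{eq:dim}, a component without insertions has degree one.
  So the two marked components meet at a single node, of some contact
  order $2j + 1$.
  They carry $k - j$ and $l - j$ further nodes, each leading to an
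  unmarked component of degree one.
  Therefore
  \begin{equation*}
    P_{k, l} = \sum_{j \le \min(k, l)} \mathfrak z_{2j + 1}\, a_{k, j}\, a_{l, j}
  \end{equation*}
  for some numbers $a_{k, j}$ with $a_{k, k} = c_k$.
  It follows that
  $\det(P_{k, l})_{k, l \le n} = \prod_{j \le n} \mathfrak z_{2j + 1} c_j^2$.
  The left-hand side is a nonzero multiple of the determinant of a
  Hilbert matrix, which is nonzero.
\end{proof}

\begin{lemma}
  \label{lem:inv}
  The degree zero part of $\mathsf C$ is invertible.
\end{lemma}
\begin{proof}
  Suppose that its $(\mu, \nu)$-entry is nonzero.
  Summing \eqref{eq:dim} over the components gives
  $\ell(\nu) \ge \ell(\mu)$.
  If equality holds, every component is rational with one relative
  marking.
  Each part $\nu_j > 1$ then lies on a component with some part
  $\mu_i > 1$.
  So $\nu$ has at least as many parts equal to $1$ as $\mu$.
  If these numbers also agree, \eqref{eq:dim} forces $\nu = \mu$.
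  The matrix is thus triangular, and it remains to invert the diagonal
  entries.

  Let $\mu_1, \dotsc, \mu_a$ be the parts greater than $1$, and
  $\mu_{a + 1} = \dots = \mu_\ell = 1$.
  For a self-map $\alpha$ of $\{1, \dotsc, \ell\}$, let $[\alpha]$ be
  the degree zero correspondence with one rational component for each
  relative marking, and with the $i$th insertion on component
  $\alpha(i)$.
  Then $[\alpha'] \circ [\alpha] = [\alpha \circ \alpha']$.
  By Lemma~\ref{lem:nonzero} and the divisor equation, the diagonal
  entry is a nonzero multiple of
  \begin{equation*}
    \mathsf x = \sum_\alpha \Big(\prod_{i > a} \mu_{\alpha(i)}\Big) [\alpha],
  \end{equation*}
  where $\alpha$ runs over the maps which permute $\{1, \dotsc, a\}$
  preserving the sizes of the parts.

  Let $\mathsf x_i$ be the partial sum over the maps which are
  injective on $\{1, \dotsc, i\}$, so that $\mathsf x_a = \mathsf x$.
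  Such maps satisfy $\mu_{\alpha(j)} = \mu_j$ for $j \le i$.
  Let $\alpha_{ij}$ send $i$ to $j$ and fix everything else.
  Since the weights $\mu_{\alpha(i)}$ sum to $d$ as $\alpha(i)$ varies,
  we have for $i > a$
  \begin{equation*}
    \mathsf x_i = \Big(1 - \frac1d \sum_{j < i} \mu_j [\alpha_{ij}]\Big)
    \circ \mathsf x_{i - 1}.
  \end{equation*}
  But $\mathsf x_\ell$ is $|\Aut\mu|$ times the averaging operator.
  So $\mathsf x$ has a left inverse in the algebra of
  $\Aut\mu \times \Aut\mu$-invariant combinations of the $[\alpha]$.
  This algebra is finite-dimensional, hence $\mathsf x$ is invertible.
\end{proof}

\subsection{Induction on the genus}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
  By Section~\ref{sec:low}, only spin curves $X$ of genus $h \ge 2$
  remain.
  We induct on $h$.
  By (D2) we may take $X = X_1 \# X_2$, with $X_1$ of genus one and
  $X_2$ of genus $h - 1$.

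  The source of a stable map of positive degree to $X$ is a stable
  curve, so the $\psi$-classes are pulled back from $\Mbar_{g, n}$.
  An insertion $\tau_0(1)$ amounts to a pullback under a forgetful map.
  A class without markings is recovered from the insertion
  $\tau_0(\omega)$ by the divisor equation.
  So it suffices to treat a nonempty monomial $M_1 M_2$ as in
  Proposition~\ref{prop:deg}.

  Define two pairs of column vectors and a matrix of correspondences by
  \begin{equation*}
    \mathsf R_i = \big([M_i | \nu]^{X_i}\big)_\nu, \quad
    \mathsf Z_i = \big([M_i \tau_\mu]^{X_i \# \PP^1}\big)_\mu, \quad
    \mathsf G = \big([\tau_\mu \tau_{\mu'}]^{\PP^1}\big)_{\mu, \mu'}.
  \end{equation*}
  The $\mathsf Z_i$ are tautological by the induction hypothesis, and
  $\mathsf G$ is tautological by Section~\ref{sec:low}.
  Let $\mathfrak z$ be the diagonal matrix with entries
  $\mathfrak z(\nu)$.
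  Proposition~\ref{prop:deg}, applied to $X_1 \# X_2$, $X_i \# \PP^1$
  and $\PP^1 \# \PP^1$, gives
  \begin{equation*}
    [M_1 M_2]^X = \mathsf R_1^t\, \mathfrak z\, \mathsf R_2, \qquad
    \mathsf Z_i = \mathsf C\, \mathfrak z\, \mathsf R_i, \qquad
    \mathsf G = \mathsf C\, \mathfrak z\, \mathsf C^t.
  \end{equation*}
  By Lemma~\ref{lem:inv}, the degree zero parts of $\mathsf C$ and
  $\mathsf G$ are invertible.
  Hence $\mathsf G^{-1}$ exists and is tautological, and
  \begin{equation}
    \label{eq:glue}
    [M_1 M_2]^X = \mathsf Z_1^t\, \mathsf G^{-1}\, \mathsf Z_2.
  \end{equation}
  The right-hand side is tautological.
  Its terms with connected source are the local classes we wanted.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of the Corollary]
  Tautological classes are algebraic, so we may assume $p_g(S) = 0$.
  The even cohomology of $S$ is then algebraic, which settles the case
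  $H^1(S) = 0$.
  Otherwise we use monodromy, as in \cite{Ja17, ABPZ}.

  By \cite[Chapter~VI]{Be96}, a minimal model of $S$ is either ruled
  over a curve $B$, or a free quotient $(C_1 \times C_2)/G$ with
  $B = C_1/G$ elliptic and $C_2/G$ rational.
  In both cases $H^1(S) = H^1(B)$.
  We deform $B$ together with the ruled surface or the cover
  $C_1 \to B$, and with the blown-up points.
  This gives a group of monodromies which fixes the even cohomology and
  is Zariski dense in $\mathrm{Sp}(H^1(S))$.

  For fixed $g$, $\beta$ and $k_i$, the GW-classes define a map
  $H^*(S^n) \to H_*(\Mbar_{g, n})$ which is invariant under this
  symplectic group.
  Its image is therefore the image of the invariant classes.
  By hard Lefschetz and the first fundamental theorem of invariant
  theory, these are spanned by products of even classes on the factors
  and of invariant classes in $H^1(S) \otimes H^1(S)$.
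  The latter are rational of type $(1, 1)$, hence algebraic.
  Since the virtual class and the $\psi$-classes are algebraic, so are
  the GW-classes.
\end{proof}

\end{document}
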